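\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\calB}{\mathcal B}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Optimal decay of semigroups]{Optimal decay of semigroups on $L^p$ and other Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the decay of bounded $C_0$-semigroups whose resolvent has a prescribed growth on the imaginary axis. The rate of Batty and Duyckaerts contains a logarithm which, for polynomial growth, Borichev and Tomilov removed in Hilbert spaces. We show that on $L^p$, $p\neq2$, the full logarithm is needed, for every growth function and even for contraction semigroups. For a general Banach space $X$ we obtain a rate in terms of the type $2$ and cotype $2$ constants of $X$ with $n$ vectors, and we show that it is attained on a subspace of $L^2(0,1;X)$. The results are applied to characterize Hilbert spaces, and to show that the exponent $|2/p-1|$ in the theorem of Weis and Wrobel cannot be lowered on $L^p$.
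\end{abstract}

\maketitle

\section{Introduction}

Let $A$ generate a bounded $C_0$-semigroup $T$ on a Banach space $X$. Suppose that
\begin{equation}\label{eq:res}
 i\R\subset\varrho(A),\qquad \|R(i\xi,A)\|\le M(|\xi|),\quad \xi\in\R,
\end{equation}
where $M:[0,\infty)\to[1,\infty)$ is non-decreasing. Batty and Duyckaerts \cite{BD} proved that $\|T(t)A^{-1}\|\lesssim 1/s$ as soon as $t$ exceeds a constant multiple of
\[
 M_{\log}(s):=M(s)\log(esM(s)),\qquad s\ge1 .
\]
For $M(s)=(1+s)^\alpha$ with $\alpha>0$ this is the rate $(\log t/t)^{1/\alpha}$. Borichev and Tomilov \cite{BT} showed that in Hilbert spaces it improves to $t^{-1/\alpha}$, and their theorem was extended to more general $M$ in \cite{BCT,RSS}. These results are standard tools for the energy decay of damped waves (see \cite{CST} and the references there).

The logarithm cannot be removed in every Banach space \cite{BT,DS}. The examples which show this are shifts on specially constructed spaces of bounded, uniformly continuous functions. This leaves the problem of what happens between these spaces and Hilbert spaces, and above all on $L^p$. Rozendaal and Veraar \cite{RV} (see also \cite{DRV}) obtained rates under type, cotype and Fourier type assumptions. Their estimates allow unbounded semigroups, and they lose a power of $t$ in comparison with \cite{BD}. We know of no earlier example on a reflexive space, and of no earlier improvement of the logarithm from the geometry of a non-Hilbertian space alone.

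We solve this problem. For every $p\in[1,\infty)\setminus\{2\}$ and every $M$, the rate of Batty and Duyckaerts is attained by a contraction semigroup on $L^p(0,1)$ (Theorem \ref{thm:Lp}). In particular, \emph{the Borichev--Tomilov theorem fails on $L^p$ for all $p\ne2$, by the full logarithmic factor}.

For general $X$, let $\kappa_X(n)$ be the product of the type $2$ and cotype $2$ constants of $X$ with $n$ vectors, and put
\begin{equation}\label{eq:MX}
 M_X(s):=\sup_{1\le u\le s}M(u)\log\Big(\frac{es}{u}\,\kappa_X\big(uM(u)\big)\Big),\qquad s\ge1.
\end{equation}
For polynomial $M$ this is comparable to $M(s)\log(e\kappa_X(sM(s)))$. We prove that $M_{\log}$ can be replaced by $M_X$ (Theorem \ref{thm:main}). We also prove that the new rate is attained, for every $X$ and every $M$, on a subspace of $L^2(0,1;X)$ (Theorem \ref{thm:sharp}). Thus the theorems of Batty--Duyckaerts and Borichev--Tomilov are the two extreme cases of one sharp estimate.

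Our examples also answer a question on fractional growth bounds (see Section \ref{ss:semigroups} for the notation). Weis and Wrobel \cite{WW} proved that $\omega_{|2/p-1|}(T)\le s_0(A)$ on $L^p$. If $X$ has type $p$ and cotype $q$, then $\omega_{2/p-2/q}(T)\le s_0(A)$ by \cite{RV}. Van Neerven \cite{vN} obtained half this exponent under a $\gamma$-boundedness assumption on the resolvent, which raises the question whether $\omega_{1/p-1/q}(T)\le s_0(A)$ always holds. The answer is negative: on $L^p$ no exponent below $|2/p-1|$ works (Theorem \ref{thm:growth}).

The proof of the upper bound rests on an idea of Hyt\"onen and Veraar \cite[Theorem 5.1]{HV}. To estimate the $R$-bound of a smooth operator-valued function, they split it into Littlewood--Paley pieces, estimate each piece by type and cotype, and use the smoothness to sum. On $[-N,N]$ the resolvent is smooth at scale $1/M(N)$, so it has about $NM(N)$ degrees of freedom. We apply their scheme to it, with multiplier norms in place of $R$-bounds and with $\kappa_X$ in place of the exponents $p$ and $q$. The use of Fourier multipliers and of powers of the resolvent follows \cite{BT,RSS,RV}. The lower bounds combine the disjoint translates of a narrow bump, which show sharpness in \cite[Example 6.2]{HV}, with the direct sums of Jordan blocks of Zabczyk \cite{Zab} and Wrobel \cite{Wro}.

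Below, $c$ and $C$ are positive constants which may change from line to line. The notation $a\lesssim b$ means $a\le Cb$, and $a\eqsim b$ means that this holds in both directions.

\section{Preliminaries}

All Banach spaces are complex and non-zero. The function $M$ is always as in the introduction.

\subsection{Type and cotype}

Let $(\gamma_k)_{k\ge1}$ be independent standard complex Gaussian variables on a probability space $\Omega$, so that $\E|\gamma_k|^2=1$. Let $c_X(n)$ and $\tau_X(n)$ be the least constants such that
\[
 \frac1{c_X(n)}\Big(\sum_{k=1}^n\|x_k\|^2\Big)^{1/2}
 \le\Big\|\sum_{k=1}^n\gamma_kx_k\Big\|_{L^2(\Omega;X)}
 \le\tau_X(n)\Big(\sum_{k=1}^n\|x_k\|^2\Big)^{1/2}
\]
for all $x_1,\dots,x_n\in X$. For real $u\ge1$ put $\kappa_X(u)=\tau_X(\lceil u\rceil)c_X(\lceil u\rceil)$. This function is non-decreasing, and $\kappa_X(1)=1$. Splitting a sum into $k$ blocks shows that $\tau_X(kn)\le\sqrt k\,\tau_X(n)$ and $c_X(kn)\le\sqrt k\,c_X(n)$. Hence
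\begin{equation}\label{eq:kappa}
 \kappa_X(kn)\le k\,\kappa_X(n),\qquad \kappa_X(n)\le n,\qquad k,n\in\Z_+ .
\end{equation}

By Fubini's theorem, $\kappa_Y\le\kappa_X$ for every closed subspace $Y$ of $L^2(0,1;X)$. If $X$ has type $p$ and cotype $q$, then $\kappa_X(n)\lesssim n^{1/p-1/q}$ by H\"older's inequality. Kwapie\'n's theorem \cite{Kwa} states that $\kappa_X$ is bounded if and only if $X$ is isomorphic to a Hilbert space. For background see \cite[Chapter 7]{HNVW}.

\subsection{The Fourier transform}

We use $\widehat f(\xi)=\int_\R e^{-i\xi u}f(u)\,du$. Fix a smooth function $\chi:\R\to[0,1]$ which is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. Define $\phi_N$ by $\widehat{\phi_N}=\chi(\cdot/N)$. The norm $\|\phi_N\|_1$ does not depend on $N$.

The function $(1-\chi(\xi))/(i\xi)^3$ and its derivative belong to $L^2$, so it is the Fourier transform of an integrable function. By scaling we obtain, for $f$ with values in any Banach space,
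\begin{equation}\label{eq:Jackson}
 \|f-\phi_N*f\|_r\le CN^{-3}\|f'''\|_r,\qquad f\in W^{3,r},\quad r\in\{2,\infty\}.
\end{equation}

\subsection{Semigroups}\label{ss:semigroups}

Let $A$ generate a $C_0$-semigroup $T$. The number $s_0(A)$ is the infimum of all $\omega$ such that $R(\lambda,A)$ exists and is uniformly bounded for $\Re\lambda>\omega$. For $\alpha\ge0$ and any $\mu$ larger than the growth bound of $T$, put
\[
 \omega_\alpha(T)=\limsup_{t\to\infty}t^{-1}\log\|T(t)(\mu-A)^{-\alpha}\| .
\]
For $\alpha\in[0,1]$ we have the moment inequality (see \cite[Section II.5]{EN})
\begin{equation}\label{eq:moment}
 \|(\mu-A)^\alpha x\|\lesssim\|x\|^{1-\alpha}\|(\mu-A)x\|^\alpha,\qquad x\in D(A).
\end{equation}
On a reflexive space the adjoint semigroup is strongly continuous. It has the same values of $\|T(t)\|$, $\|R(\lambda,A)\|$, $\|T(t)A^{-1}\|$ and $\omega_\alpha(T)$.

\section{Smooth multipliers}

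We first treat a single Littlewood--Paley piece. The Gaussian argument is taken from \cite{Kwa}.

\begin{lemma}\label{lem:poly}
Let $n\ge1$ and $P(\theta)=\sum_{|l|\le n}a_le^{-il\theta}$ with $a_l\in\calB(X)$. Then the operator $(y_k)_k\mapsto(\sum_la_ly_{k-l})_k$ on $\ell^2(\Z;X)$ has norm at most $16\kappa_X(n)^2\|P\|_\infty$.
\end{lemma}

\begin{proof}
Let $(u_{jk})$ be a unitary $d\times d$ matrix. The vector $(\sum_j\gamma_ju_{jk})_{k\le d}$ has the same distribution as $(\gamma_k)_{k\le d}$, so
\[
 \Big(\sum_j\Big\|\sum_ku_{jk}y_k\Big\|^2\Big)^{1/2}
 \le c_X(d)\Big\|\sum_k\gamma_ky_k\Big\|_{L^2(\Omega;X)}
 \le\kappa_X(d)\Big(\sum_k\|y_k\|^2\Big)^{1/2}.
\]
Cyclic convolution with $(a_l)$ on $\Z/3n\Z$ is diagonalized by the unitary Fourier matrix, and the diagonal entries are $P(2\pi j/3n)$. Its norm on $\ell^2_{3n}(X)$ is therefore at most $\kappa_X(3n)^2\|P\|_\infty$.

Partition $\Z$ into intervals $I$ of $n$ points, and let $3I$ be the concentric interval of $3n$ points. On $I$, the convolution of $y$ agrees with the cyclic convolution of $y|_{3I}$. Summing over $I$ gives the bound $\sqrt3\,\kappa_X(3n)^2\|P\|_\infty$. Now use \eqref{eq:kappa}.
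\end{proof}

The next result is a counterpart of \cite[Theorem 5.1]{HV} for multiplier norms.

\begin{proposition}\label{prop:mult}
Let $N,L\ge1$. Let $m\in C^3(\R;\calB(X))$ be supported in $[-N,N]$, with $\|m\|_\infty\le1$ and $\|m'''\|_\infty\le L^3$. Then for all $f\in L^1(\R;X)\cap L^2(\R;X)$,
\[
 \|\mathcal F^{-1}(m\widehat f\,)\|_{2}\le C\kappa_X(NL)^2\|f\|_{2},
\]
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Let $n=\lceil NL\rceil$, and let $\widetilde m$ be the $2\pi$-periodic function which equals $m(N\theta)$ for $|\theta|\le\pi$. Then $\|\widetilde m'''\|_\infty\le n^3$ and
\[
 m(\xi)=\chi(\xi/2N)\,\widetilde m(\xi/N),\qquad\xi\in\R.
\]
Put $P_0=\phi_n*\widetilde m$ and $P_j=(\phi_{2^jn}-\phi_{2^{j-1}n})*\widetilde m$ for $j\ge1$. Then $P_j$ is a trigonometric polynomial of degree at most $2^jn$. By \eqref{eq:Jackson}, $\|P_j\|_\infty\le C8^{-j}$ and $\widetilde m=\sum_jP_j$ uniformly.

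Let $a_{j,l}$ be the coefficients of $P_j$. The operator with symbol $P_j(\xi/N)$ is $S_jf=\sum_la_{j,l}f(\cdot-l/N)$. It acts separately on each coset of $N^{-1}\Z$. By Lemma \ref{lem:poly} and \eqref{eq:kappa},
\[
 \|S_j\|_{\calB(L^2(\R;X))}\le C\kappa_X(2^jn)^28^{-j}\le C2^{-j}\kappa_X(n)^2 .
\]
Finally, $\mathcal F^{-1}(m\widehat f\,)=\sum_jS_j(\phi_{2N}*f)$, since the Fourier transform of this series converges in $L^1$ to $m\widehat f$. The result follows by summation.
\end{proof}

\section{Decay rates}

\begin{theorem}\label{thm:main}
Let $T$ be a $C_0$-semigroup on $X$ with $\|T(t)\|\le K$, and assume \eqref{eq:res}. There is a constant $C$, depending only on $K$ and $M(0)$, such that
\[
 \|T(t)A^{-1}\|\le\frac Cs\qquad\text{for all $s\ge1$ and $t\ge64M_X(s)$}.
\]
\end{theorem}

\begin{remark}\label{rem:cases}
By \eqref{eq:kappa}, $M_X\le2M_{\log}$, so the theorem contains the rate of \cite{BD}. Suppose that $M$ has positive increase, that is, $M(u)\lesssim(u/s)^aM(s)$ for some $a>0$ and all $1\le u\le s$. Then
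\[
 M_X(s)\eqsim M(s)\log\big(e\kappa_X(sM(s))\big).
\]
For Hilbert spaces this gives the rates of \cite{BT,RSS}. If $X$ has type $p$ and cotype $q$ for all $p<2<q$, then $\log\kappa_X(n)=o(\log n)$, and hence $M_X=o(M_{\log})$. This applies, for example, to $(\bigoplus_k\ell^{p_k}_{n_k})_{\ell^2}$ whenever $p_k\to2$ with $1<p_k<\infty$.
\end{remark}

The main step is an estimate which involves only one frequency window.

\begin{lemma}\label{lem:window}
Let $\|T(t)\|\le K$ and $N,L\ge1$. Assume that $i\xi\in\varrho(A)$ and $\|R(i\xi,A)\|\le L$ for $|\xi|\le N$. Then for $x\in D(A^3)$ and $t\ge0$,
\[
 \|T(t)x\|\le CK^2\Big(\kappa_X(NL)^2e^{-t/(16L)}\|x\|+N^{-3}\sum_{l=0}^3\|A^lx\|\Big),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The estimate is trivial for $t\le56L$, so let $t>56L$. Put $\omega=1/(8L)$, and let $k\ge3$ be the largest integer with $(2k+1)/\omega\le t$. Then $k\ge t/(16L)-\frac32$. For $j\ge0$ define
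\[
 g_j(u)=\frac{\omega^{j+1}u^j}{j!}e^{-\omega u},\qquad v_j(u)=g_j(u)T(u)x,\qquad u>0,
\]
and extend both functions by zero. Then $\widehat{v_j}(\xi)=(\omega R(\omega+i\xi,A))^{j+1}x$.

We have $\|g_j\|_2^2=\frac\omega2\binom{2j}{j}4^{-j}$. Thus $\|g_0\|_2\le\sqrt{2k+1}\,\|g_k\|_2$ and $\|g_{j-1}\|_2\le\sqrt2\,\|g_j\|_2$. Since $g_j'=\omega(g_{j-1}-g_j)$ for $j\ge1$, it follows that $\|g_k^{(l)}\|_2\le\|g_k\|_2$ for $l\le3$. By \eqref{eq:Jackson} and the Leibniz rule,
\begin{equation}\label{eq:high}
 \|v_k-\phi_N*v_k\|_2\le CKN^{-3}\|g_k\|_2\sum_{l=0}^3\|A^lx\| .
\end{equation}

Next, $\phi_N*v_k=\mathcal F^{-1}(m\widehat{v_0})$, where
\[
 m(\xi)=\chi(\xi/N)\big(\omega R(\omega+i\xi,A)\big)^k .
\]
For $|\xi|\le N$ the Neumann series gives $\|R(\omega+i\xi,A)\|\le2L$. Hence $\|m\|_\infty\le4^{-k}$ and $\|m'''\|_\infty\le Ck^3L^34^{-k}$. Proposition \ref{prop:mult} yields
\begin{equation}\label{eq:low}
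\begin{split}
 \|\phi_N*v_k\|_2&\le Ck^34^{-k}\kappa_X(NL)^2K\|g_0\|_2\|x\|\\
 &\le CKe^{-k}\kappa_X(NL)^2\|g_k\|_2\|x\| .
\end{split}
\end{equation}

The probability density $g_k^2/\|g_k\|_2^2$ has mean $(2k+1)/(2\omega)\le t/2$. By Markov's inequality, at least half of its mass lies in $[0,t]$. For $u\in[0,t]$ we have $\|T(t)x\|\le K\|T(u)x\|$. Therefore
\[
 \|g_k\|_2\|T(t)x\|\le\sqrt2\,K\|v_k\|_2 .
\]
Insert \eqref{eq:high} and \eqref{eq:low}, and divide by $\|g_k\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\|A^{-1}\|\le M(0)$, it suffices to estimate $T(t)x$ for $x\in D(A)$ with $\|x\|+\|Ax\|\le1$. Let $F_j=(2^jR(2^j,A))^3$ for $j\ge0$. From $\|\lambda R(\lambda,A)\|\le K$ and $\lambda R(\lambda,A)-I=AR(\lambda,A)$ for $\lambda>0$ we obtain
\[
 \|x-F_jx\|\le C2^{-j},\qquad\|A^lF_jx\|\le C2^{j(l-1)},\quad l=1,2,3 .
\]
Put $x_0=F_0x$ and $x_j=(F_j-F_{j-1})x$ for $j\ge1$. Then $\|x_j\|\le C2^{-j}$ and $\sum_{l=0}^3\|A^lx_j\|\le C4^j$.

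Let $2^{j_0}\le s<2^{j_0+1}$. For $j\le j_0$ we apply Lemma \ref{lem:window} to $x_j$, with $N=(2^js)^{1/2}\in[1,s]$ and $L=M(N)$. By \eqref{eq:MX},
\[
 t\ge64L\log\big(s\kappa_X(NL)/N\big),
\]
so that $\kappa_X(NL)^2e^{-t/(16L)}\le(N/s)^4=4^js^{-2}$. Consequently,
\[
 \|T(t)x_j\|\le C\big(2^js^{-2}+2^{j/2}s^{-3/2}\big).
\]
The sum of these terms over $j\le j_0$ is at most $C/s$. The remaining vector $x-F_{j_0}x$ has norm at most $C/s$.
\end{proof}

\section{Perturbations of periodic groups}

All our examples come from an operator which has norm one, but is a strict contraction on each eigenspace of a periodic group. The resolvent only detects the second property.

\begin{lemma}\label{lem:periodic}
Let $U$ be a $1$-periodic $C_0$-group of isometries on a Banach space $Z$, with generator $D$ and spectral projections $\Pi_k=\int_0^1e^{-2\pi ikt}U(t)\,dt$. Let $B$ be a contraction which commutes with $U$, and assume that $\|B|_{\Pi_kZ}\|\le\rho<1$ for all $k\in\Z$. Then $G=D+B$ generates the group $U(t)e^{tB}$. Moreover, every $\lambda$ with $\Re\lambda>\rho$ belongs to $\varrho(G)$, and
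\[
 \|R(\lambda,G)\|\le1+\frac1{\Re\lambda-\rho}.
\]
\end{lemma}

\begin{proof}
The first assertion is clear. Choose $k_0$ with $|\Im\lambda-2\pi k_0|\le\pi$, and put
\[
 w(t)=\sum_{k\ne k_0}\frac{e^{-2\pi ikt}}{\lambda-2\pi ik},\qquad Wz=\int_0^1w(t)U(t)z\,dt .
\]
We have $\|w\|_{L^2(0,1)}^2\le\sum_{l\neq0}(2\pi|l|-\pi)^{-2}=\frac14$, so $\|W\|\le\frac12$. The spaces $\Pi_kZ$ span a dense subspace by Fej\'er's theorem. Testing on them shows that $W=R(\lambda,D)(I-\Pi_{k_0})$.

The contractive projection $\Pi_{k_0}$ commutes with $D$ and $B$. On its kernel, $\lambda-G$ has the inverse $(I-WB)^{-1}W$. On its range, $\lambda-G=\lambda-2\pi ik_0-B$, which is invertible by the Neumann series. Thus
\[
 R(\lambda,G)=(I-WB)^{-1}W+(\lambda-2\pi ik_0-B|_{\Pi_{k_0}Z})^{-1}\Pi_{k_0}.
\]
The two terms have norms at most $1$ and $(\Re\lambda-\rho)^{-1}$.
\end{proof}

\begin{lemma}\label{lem:Poisson}
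Let $1\le r<\infty$ and $Z=(\bigoplus_{j\ge0}Z_j)_{\ell^r}$. Let $B\in\calB(Z)$ map each $Z_j$ into $Z_{j+1}$. Let $J\ge1$, and let $y\in Z_0$ satisfy $1\le\|B^jy\|\le2$ for $0\le j\le2J$. Then $x=\sum_{j=0}^{J-1}B^jy$ satisfies
\[
 \|e^{t(B-I)}x\|\ge\tfrac18\|x\|,\qquad0\le t\le J/2 .
\]
\end{lemma}

\begin{proof}
We can write $e^{t(B-I)}x=\sum_lb_lB^ly$ with $b_l\ge0$. By Markov's inequality for the Poisson distribution,
\[
 \sum_{l<2J}b_l\ge J\sum_{l\le J}e^{-t}\frac{t^l}{l!}\ge\frac J2 .
\]
The vectors $B^ly$ lie in different summands. Hence H\"older's inequality gives
\[
 \|e^{t(B-I)}x\|\ge(2J)^{1/r-1}J/2\ge J^{1/r}/4,
\]
whereas $\|x\|\le2J^{1/r}$.
\end{proof}

We give two instances of this situation. In the first one, $U$ is a translation group and $B$ separates the frequencies according to their next binary digit.

\begin{example}\label{ex:Lp}
Let $1\le p<2$ and $\rho=2^{1-2/p}$. There is a space $Z=(\bigoplus_jZ_j)_{\ell^p}$, isometric to $L^p(0,1)$, with operators $U$ and $B$ as in Lemma \ref{lem:periodic} and $BZ_j\subset Z_{j+1}$, such that the following holds. For every $J\ge1$ there is a $y_J\in Z_0\cap D(D^2)$ with
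\begin{equation}\label{eq:bump}
 \|B^jy_J\|=1\quad(0\le j\le J),\qquad\|D^ly_J\|\le C2^{lJ}\quad(l=1,2),
\end{equation}
where $C$ does not depend on $J$.
\end{example}

\begin{proof}
Let $\T=\R/\Z$. For $j\ge0$ and $0\le a<2^j$ define
\[
 Q_{j,a}f=2^{-j}\sum_{l=0}^{2^j-1}e^{-2\pi ial2^{-j}}f(\cdot+l2^{-j}),\qquad f\in L^p(\T).
\]
This is the projection onto the functions with spectrum in $a+2^j\Z$. Its range is
\[
 Y_{j,a}=\{f\in L^p(\T):f(\cdot+2^{-j})=e^{2\pi ia2^{-j}}f\}.
\]
Restriction to $(0,2^{-j})$, followed by rescaling, shows that $Y_{j,a}$ is isometric to $L^p(0,1)$. Let $Z_j=(\bigoplus_aY_{j,a})_{\ell^p}$. Then $Z$ is isometric to $L^p(0,1)$ as well.

Let $U(t)$ be translation by $t$ on each summand. For $f\in Y_{j,a}$ put $f_0=Q_{j+1,a}f$ and $f_1=Q_{j+1,a+2^j}f$, and define
\[
 Bf=(\rho f_0,\rho f_1)\in Y_{j+1,a}\oplus Y_{j+1,a+2^j}.
\]
We have $f=f_0+f_1$ and $f(\cdot+2^{-j-1})=e^{\pi ia2^{-j}}(f_0-f_1)$. Hence $\|f_0\pm f_1\|_p=\|f\|_p$. Since $p\le2$, all $u,v\in\C$ satisfy
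\begin{align*}
 |u|^p+|v|^p&\le2^{1-p/2}(|u|^2+|v|^2)^{p/2}\\
 &=2^{1-p}(|u+v|^2+|u-v|^2)^{p/2}\le2^{1-p}(|u+v|^p+|u-v|^p).
\end{align*}
Integration gives $\|f_0\|_p^p+\|f_1\|_p^p\le\rho^{-p}\|f\|_p^p$. Different summands are mapped into different summands, so $B$ is a contraction on $Z$. It clearly commutes with $U$.

For each $j$, the character $e^{2\pi ik\cdot}$ belongs to exactly one of the spaces $Y_{j,a}$. Thus $\Pi_kZ$ is a copy of $\ell^p$, on which $B$ acts as $\rho$ times the shift.

Finally, fix $\eta\in C_c^\infty(0,1)$ with $\|\eta\|_p=1$, and let $y_J=2^{J/p}\eta(2^J\cdot)\in Y_{0,0}$. The bounds for the derivatives are clear. We have $B^jy_J=\rho^j(Q_{j,a}y_J)_a$. For $j\le J$, the translates which form $Q_{j,a}y_J$ are disjointly supported, so $\|Q_{j,a}y_J\|_p^p=2^{j(1-p)}$. It follows that $\|B^jy_J\|^p=\rho^{jp}2^{j(2-p)}=1$.
\end{proof}

\begin{example}\label{ex:X}
Let $X$ be a Banach space, and let $n$ be an integer with $\kappa_X(n)\ge32^2$. There is a finite-dimensional space $Z=(\bigoplus_jZ_j)_{\ell^2}$, isometric to a subspace of $L^2(0,1;X)$, with the following properties.
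\begin{enumerate}
\item There are $U$ and $B$ as in Lemma \ref{lem:periodic}, with $\rho=\frac12$ and $\|D\|\le2\pi n$.
\item The assumptions of Lemma \ref{lem:Poisson} hold with some $J\ge c\log\kappa_X(n)$, where $c$ is an absolute constant.
\end{enumerate}
\end{example}

\begin{proof}
For non-zero $x_1,\dots,x_n\in X$, consider the following two norms on $\C^n$:
\[
 a\mapsto\Big(\sum_k\|a_kx_k\|^2\Big)^{1/2},\qquad a\mapsto\Big\|\sum_k\gamma_ka_kx_k\Big\|_{L^2(\Omega;X)}.
\]
They agree on the unit vectors $e_k$. They depend only on the moduli $|a_k|$, and hence are monotone in these moduli.

One of $\tau_X(n)$ and $c_X(n)$ is at least $\kappa_X(n)^{1/2}$. We can therefore choose the $x_k$, and label the two norms as $|\cdot|_0$ and $|\cdot|_1$, so that some $y\in\C^n$ satisfies
\[
 |y|_0=1,\qquad\theta:=|y|_1\ge\tfrac12\kappa_X(n)^{1/2}\ge16 .
\]
Let $J\ge1$ be the largest integer with $16^J\le\theta$. Then $J\ge c\log\kappa_X(n)$. For $0\le j\le2J$, let $Z_j$ be $\C^n$ with the norm
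\[
 \|a\|_{Z_j}^2=|a|_0^2+(4^j/\theta)^2|a|_1^2,
\]
and let $Z_j=\{0\}$ for $j>2J$. Each $Z_j$ embeds isometrically into $\ell^2_n(X)\oplus_2L^2(\Omega;X)$, so $Z$ embeds isometrically into $L^2(0,1;X)$.

On each $Z_j$ put $U(t)a=(e^{2\pi ikt}a_k)_{k=1}^n$. This is an isometric group with $\|D\|\le2\pi n$. Let $B$ send $a\in Z_j$ to $a/4\in Z_{j+1}$ for $j<2J$, and let $B=0$ on $Z_{2J}$. Then $B$ is a contraction which commutes with $U$. Since $4^j/\theta\le1$, we have $\|x_k\|\le\|e_k\|_{Z_j}\le\sqrt2\,\|x_k\|$. Hence $\|B|_{\Pi_kZ}\|\le\sqrt2/4\le\frac12$. Finally, regarding $y$ as an element of $Z_0$, we have $\|B^jy\|^2=1+16^{-j}$ for $j\le2J$.
\end{proof}

\section{Sharpness of the decay rate}

\begin{theorem}\label{thm:Lp}
Let $p\in[1,\infty)\setminus\{2\}$. There is a constant $c=c(p)>0$ with the following property. For every $M$ there is a $C_0$-semigroup of contractions on $L^p(0,1)$ which satisfies \eqref{eq:res} and
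\[
 \|T(t)A^{-1}\|\ge\frac cs\qquad\text{for all $s\ge1$ and $0\le t\le cM_{\log}(s)$}.
\]
In particular, for $M(s)=(1+s)^\alpha$ with $\alpha>0$,
\[
 \|T(t)A^{-1}\|\eqsim\Big(\frac{\log t}{t}\Big)^{1/\alpha},\qquad t\ge2 .
\]
\end{theorem}

\begin{theorem}\label{thm:sharp}
There is an absolute constant $c>0$ with the following property. For every Banach space $X$ and every $M$ there are a closed subspace $Y$ of $L^2(0,1;X)$ and a $C_0$-semigroup of contractions on $Y$ which satisfies \eqref{eq:res} and
\[
 \|T(t)A^{-1}\|\ge\frac cs\qquad\text{for all $s\ge1$ and $0\le t\le cM_X(s)$}.
\]
\end{theorem}

\begin{remark}
Since $\kappa_Y\le\kappa_X$, Theorem \ref{thm:main} gives the matching upper bound on $Y$. One cannot take $Y=X$ in general, because on $\ell^\infty$ every generator is bounded \cite{Lotz}. We do not know whether one can always take $Y=L^2(0,1;X)$. We have not tried to optimize the constants in front of $M_{\log}$ and $M_X$.
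\end{remark}

Both semigroups are direct sums. For an integer $N\ge1$, we call a bounded operator $H$ an \emph{$N$-block} if
\[
 \|H\|\le2N,\qquad\|e^{tH}\|\le1\quad(t\ge0),\qquad\|R(i\xi,H)\|\le M(N)\quad(\xi\in\R).
\]
The simplest example is $H=-M(N)^{-1}I$, which we call the scalar $N$-block.

\begin{lemma}\label{lem:sum}
Let $1\le r<\infty$, and let $H_\nu$ be an $N_\nu$-block on a space $E_\nu$, for $\nu$ in a countable set. Then $T(t)=\bigoplus_\nu e^{t(H_\nu+4iN_\nu)}$ is a $C_0$-semigroup of contractions on $(\bigoplus_\nu E_\nu)_{\ell^r}$. Its generator satisfies \eqref{eq:res}, and for all $\nu$,
\[
 \|T(t)A^{-1}\|\ge\frac{\|e^{tH_\nu}\|}{6N_\nu}.
\]
\end{lemma}

\begin{proof}
Strong continuity follows from the density of the finitely supported sequences. Put $A_\nu=H_\nu+4iN_\nu$. If $|\xi|\ge N_\nu$, then $\|R(i\xi,A_\nu)\|\le M(N_\nu)\le M(|\xi|)$. If $|\xi|\le N_\nu$, then the Neumann series gives
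\[
 \|R(i\xi,A_\nu)\|\le(3N_\nu-2N_\nu)^{-1}\le1\le M(|\xi|).
\]
Taking the supremum over $\nu$ proves \eqref{eq:res}. The last assertion follows from $\|A_\nu\|\le6N_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
By duality we may assume that $1\le p<2$. We use the notation of Example \ref{ex:Lp}, and put $\Lambda=1+(1-\rho)^{-1}$. By Lemma \ref{lem:periodic}, $G-I$ generates a contraction semigroup, and $\|R(\mu,G-I)\|\le\Lambda$ for $\Re\mu\ge0$.

Let $N\ge1$ be an integer and $L=M(N)$, and assume that $NL\ge2$. Put $\e=2\Lambda/L$ and $G_\e=\e(G-I)$, so that $\|R(\mu,G_\e)\|\le L/2$ for $\Re\mu\ge0$. Consider the Yosida approximation
\[
 H=N^2R(N,G_\e)-N .
\]
Since $\|NR(N,G_\e)\|\le1$, we have $\|H\|\le2N$ and $\|e^{tH}\|\le1$. For $\lambda\in i\R$, the number $\mu=\lambda N/(\lambda+N)$ has non-negative real part, and
\[
 \lambda-H=(\lambda+N)(\mu-G_\e)R(N,G_\e).
\]
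Therefore
\[
 R(\lambda,H)=\frac1{\lambda+N}+\frac{N^2}{(\lambda+N)^2}R(\mu,G_\e),
\]
which has norm at most $1/N+L/2\le L$. Thus $H$ is an $N$-block.

For $J\ge1$ let $x=\sum_{j<J}B^jy_{2J}$, so that $\|x\|=J^{1/p}$. The operator $D$ commutes with the contraction $B$, and it preserves the summands of $Z$. Hence \eqref{eq:bump} gives $\|D^lx\|\le C4^{lJ}\|x\|$ for $l=1,2$. It follows that $\|(G-I)^2x\|\le C_116^J\|x\|$, with $C_1=C_1(p)\ge1$.

Let $0\le t\le J/(2\e)$. By Lemma \ref{lem:Poisson},
\[
 \|e^{tG_\e}x\|=\|e^{\e t(B-I)}x\|\ge\tfrac18\|x\| .
\]
The semigroups generated by $H$ and $G_\e$ are contractive and commute, and $(H-G_\e)x=R(N,G_\e)G_\e^2x$. Thus
\[
 \|e^{tH}x-e^{tG_\e}x\|\le\frac tN\|G_\e^2x\|
 \le\frac{C_1\Lambda J16^J}{NL}\|x\|\le\frac{C_1\Lambda32^J}{NL}\|x\| .
\]
Put $C_0=16\cdot32\,C_1\Lambda$. If $NL\ge C_0$, let $J\ge1$ be the largest integer with $16C_1\Lambda32^J\le NL$. Then $J\ge c\log(eNL)$, and we obtain
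\begin{equation}\label{eq:block}
 \|e^{tH}\|\ge\tfrac1{16},\qquad0\le t\le cM_{\log}(N).
\end{equation}
If $NL<C_0$, then $M_{\log}(N)\le L\log(eC_0)$. In that case the scalar $N$-block on $L^p(0,1)$ satisfies \eqref{eq:block}, after decreasing $c$ if necessary.

Apply Lemma \ref{lem:sum} with $r=p$ to these blocks, one for each $N$. The resulting space is isometric to $L^p(0,1)$. Given $s\ge1$, the block with $N=\lceil s\rceil\le2s$ gives the required estimate.

For $M(s)=(1+s)^\alpha$ and large $t$, take $s$ to be a large multiple of $(t/\log t)^{1/\alpha}$ to obtain the lower bound. Take $s$ to be a small multiple of it in Theorem \ref{thm:main} to obtain the upper bound. On bounded time intervals both sides are bounded above and below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Put $\kappa_0=26\cdot32^2$. Let $N\ge1$ be an integer and $L=M(N)$, and suppose that $\kappa_X(NL)\ge\kappa_0$. Let $n=\lfloor NL/13\rfloor$. By \eqref{eq:kappa}, $n\ge1$ and $\kappa_X(n)\ge\kappa_X(NL)/26$. Thus Example \ref{ex:X} applies, and we put
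\[
 H=\frac3L(G-I).
\]
This operator generates a contraction semigroup, and $\|H\|\le3(2\pi n+2)/L\le2N$. By Lemma \ref{lem:periodic}, $\|R(i\xi,H)\|\le L$ for $\xi\in\R$. Hence $H$ is an $N$-block. Lemma \ref{lem:Poisson} gives $\|e^{tH}\|\ge\frac18$ for $t\le JL/6$, and so
\begin{equation}\label{eq:blockX}
 \|e^{tH}\|\ge\tfrac18,\qquad0\le t\le cM(N)\log\kappa_X(NM(N)).
\end{equation}

Apply Lemma \ref{lem:sum} with $r=2$ to all these blocks, together with the scalar $N$-blocks on $\C$ for all $N\ge1$. The resulting space is isometric to a closed subspace of $L^2(0,1;X)$. For $s\ge1$ we have $M_X(s)\le\Theta_1+\Theta_2$, where
\[
 \Theta_1=\sup_{1\le u\le s}M(u)\log(es/u),\qquad\Theta_2=M(s)\log\kappa_X(sM(s)).
\]

If $t\le\Theta_1/2$, choose $u\in[1,s]$ with $t\le M(u)\log(es/u)$. The scalar block with $N=\lceil u\rceil$ gives
\[
 \|T(t)A^{-1}\|\ge\frac{e^{-t/M(u)}}{12u}\ge\frac1{12es}.
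\]
If $\kappa_X(sM(s))<\kappa_0$, then $\Theta_2\le\Theta_1\log\kappa_0$, and we are done. Otherwise, \eqref{eq:blockX} with $N=\lceil s\rceil$ also gives $\|T(t)A^{-1}\|\ge1/(96s)$ for $t\le c\,\Theta_2$. The two estimates together prove the theorem.
\end{proof}

\section{Applications}

\subsection{Characterizations of Hilbert spaces}

The Gearhart--Pr\"uss theorem (see \cite{Pr} or \cite[Theorem V.1.11]{EN}) implies that a bounded semigroup on a Hilbert space is exponentially stable if its resolvent is bounded on $i\R$. This result and the Borichev--Tomilov theorem have the following converse.

\begin{corollary}
Let $X$ be a Banach space and $\alpha>0$. The following assertions are equivalent, where $T$ ranges over all $C_0$-semigroups of contractions on closed subspaces of $L^2(0,1;X)$:
\begin{enumerate}
\item $X$ is isomorphic to a Hilbert space.
\item If \eqref{eq:res} holds with $M(s)=(1+s)^\alpha$, then $\|T(t)A^{-1}\|=O(t^{-1/\alpha})$ as $t\to\infty$.
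\item If \eqref{eq:res} holds with $M=1$, then $T$ is exponentially stable.
\end{enumerate}
\end{corollary}

\begin{proof}
That (1) implies (2) and (3) is the content of the two theorems just mentioned.

Assume (2), and apply it to the semigroup of Theorem \ref{thm:sharp} at the time $t=cM_X(s)$. This gives $M_X(s)\lesssim s^\alpha$. Since $M_X(s)\ge s^\alpha\log\kappa_X(s)$, the function $\kappa_X$ is bounded. Kwapie\'n's theorem now gives (1).

If (1) fails, then $\kappa_X$ is unbounded. By \eqref{eq:blockX}, the semigroup of Theorem \ref{thm:sharp} with $M=1$ satisfies $\|T(t)\|\ge\frac18$ for all $t\ge0$. Hence (3) fails.
\end{proof}

\subsection{Fractional growth bounds}

It is known that on $L^p$ the resolvent does not determine the spectrum of the semigroup as it does in Hilbert spaces (see \cite{MS}). The next result gives the exact loss of smoothness. The exponent of Weis and Wrobel is also known to be optimal on the spaces $L^p\cap L^{p'}$ (see \cite{WW,vN}). There, however, it equals the difference of the reciprocals of the type and the cotype, whereas on $L^p$ it is twice that difference.

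\begin{theorem}\label{thm:growth}
Let $p\in[1,\infty)\setminus\{2\}$ and $\beta=|2/p-1|$. There is a $C_0$-semigroup on $L^p(0,1)$ with $\|T(t)\|\le e^t$ such that
\[
 s_0(A)\le2^{-\beta},\qquad\omega_\alpha(T)\ge2^{-\alpha}\quad\text{for all }\alpha\in[0,1].
\]
In particular, $\omega_\alpha(T)>s_0(A)$ for every $\alpha\in[0,\beta)$.
\end{theorem}

\begin{proof}
By duality we may assume that $p<2$. Let $A=G$ be the generator from Example \ref{ex:Lp}. Then $\|T(t)\|=\|e^{tB}\|\le e^t$, and Lemma \ref{lem:periodic} gives $s_0(A)\le\rho=2^{-\beta}$.

By \eqref{eq:bump} and \eqref{eq:moment}, $\|(2-A)^\alpha y_J\|\lesssim2^{\alpha J}$. Taking the component in $Z_J$ shows that
\[
 \|T(t)y_J\|=\|e^{tB}y_J\|\ge t^J/J! .
\]
At the times $t=2^\alpha J$, Stirling's formula therefore gives
\[
 \|T(t)(2-A)^{-\alpha}\|\gtrsim\frac{J^J}{J!}\gtrsim J^{-1/2}e^{J}=J^{-1/2}\exp(2^{-\alpha}t).
\]
Letting $J\to\infty$, we conclude that $\omega_\alpha(T)\ge2^{-\alpha}$.
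\end{proof}

The space $L^p$ has type $p\wedge2$ and cotype $p\vee2$, and the reciprocals of these numbers differ by $\beta/2$. Hence the $\gamma$-boundedness assumption in \cite{vN} cannot be weakened to uniform boundedness, and the factor $2$ in the estimate of \cite{RV} cannot be decreased.

\end{document}
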